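\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\hh}[1]{h\langle\mathbf #1\rangle}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Orbital integrals of wildly ramified elements of $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The geometric side of the trace formula for $GL_n$ leads to a counting
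problem, which we begin by describing. Let $F$ be a non-archimedean local
field, with valuation ring $\cO$, uniformizer $\epsilon$, and residue field
$k$ of cardinality $q$. Let $\gamma\in M_n(F)$ have square-free characteristic
polynomial, so that $E=F[\gamma]$ is a product of fields. Pick a uniformizer
in each factor, and let $\Lambda\subset E^\times$ be the group they generate.
One would like to know the number $N(\gamma)$ of $\Lambda$-orbits on the set
\[
\{\text{$\cO$-lattices } L\subset F^n:\gamma L\subset L\}.
\]
This number is the orbital integral at $\gamma$ of the characteristic function
of $M_n(\cO)$. More generally one asks for the orbital integrals of parahoric
subalgebras, and of all functions in the spherical Hecke algebra.

For tamely ramified $E$ there is a good answer. Waldspurger \cite{W1,W2} gave
recursive procedures for Shalika germs and spherical orbital integrals.
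Kivinen and Tsai \cite{KT} turned his recursion for germs into a formula
involving Dyck paths, and deduced that $N(\gamma)$ is a polynomial in $q$.
These methods descend through intermediate fields of $E/F$, which are read off
from a Puiseux expansion of $\gamma$. A wildly ramified element has no such
expansion, and the intermediate fields need not exist. Outside the tame case
there are formulas in small rank (see \cite{Ko} for $n=3$) and for Bass orders
(see \cite{CH}), as well as the general bounds of Yun \cite{Yu}. The recent
preprint \cite{PB} studies polynomiality for plane branches, with complex
geometry as input. As far as we know, no formula has been available for
general wildly ramified elements. The gap matters globally, since a number
field of degree $n$ may be wildly ramified at any prime $p\le n$.

In the tame case $\gamma$ is described by the valuations of its roots, the
invariant studied by Goresky, Kottwitz and MacPherson \cite{GKM}. Already for
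$n=2$ this invariant is inadequate in general. Over $\mathbb F_2((\epsilon))$
the polynomials
\[
t^2+\epsilon^2t+\epsilon,\qquad t^2+\epsilon^2t+\epsilon^3
\]
define ramified quadratic extensions and have the same discriminant, yet
$N(\gamma)$ is $1$ for the first and $3$ for the second. What distinguishes
them is the slope of the Newton polygon.

The goal of this paper is to solve the problem for every $F$ and every
$\gamma$. When $E$ is a field, a version of MacLane's algorithm \cite{ML}
attaches to $\gamma$ slopes $d_i/e_i$, residue degrees $f_i$, and an integer
$m$. Theorems \ref{thm.order} and \ref{thm.orb} say that the parahoric orbital
integrals of $\gamma$ are the coefficients of the symmetric function
\[
\psi_{f_0}\,\Phi_{d_1/e_1}\,\psi_{f_1}\cdots\Phi_{d_t/e_t}\,\psi_{f_t}(h_m).
\]
Here $\psi_f$ raises each variable to the power $f$, and $\Phi_{d/e}$ is an
explicit sum over lattice paths. A second formula of the same kind gives all
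spherical orbital integrals. For general $E$ one multiplies such expressions
together. Up to normalization the operators $\Phi_{d/e}$ are those of
\cite{KT}. What is new is that they compute the integrals with no tameness
hypothesis, in mixed as well as equal characteristic. Our proof does not use
the tame case.

The method is adapted from \cite{GKM}. There the size of a stratum defined by
valuations is found by removing one leading term at a time, using successive
approximations and the valuation of a Jacobian \cite[\S\S10.3, 11.1]{GKM}. We
use successive approximations to show that one step of the algorithm acts on
symmetric functions by \emph{some} linear operator, which depends only on the
slope and the residue field. We then identify the operator by computing the
volume of a Newton stratum in two ways, one of which uses the Jacobian for
passage to a Levi subgroup. Working with averages over strata means that no
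individual orbital integral has to be evaluated.

Three other ideas are borrowed. The duality argument in Lemma \ref{lem.surj}
is modeled on \cite{GKM2}. Counting modules by lifting generators and
relations from an associated graded module follows \cite{Pi,GMO}. The
induction in Proposition \ref{prop.vol} is of Harder--Narasimhan type, as in
\cite{Re}.

We obtain two further results. The integrals depend on $F$ only through $q$,
and do so polynomially (Corollary \ref{cor.poly}). The Shalika germs of
$\mathfrak{gl}_n$ over a $p$-adic field are determined for every $p$
(Corollary \ref{cor.germ}). Our arguments only count points, so they do not
describe the cohomology of affine Springer fibers, and they do not treat
groups other than $GL_n$.

\section{Basic notation and definition of $\Phi_{d/e}$}

\subsection{Notation concerning symmetric functions}
Let $\Sym=\bigoplus\Sym_n$ be the ring of symmetric functions in
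$X_1,X_2,\dots$ over $\mathbb C$, and $h_n$ the complete symmetric function.
Let $\psi_f$ be the substitution $X_i\mapsto X_i^f$. A composition
$\mu=(\mu_1,\dots,\mu_r)$ may have zero parts, and $X^\mu=\prod X_i^{\mu_i}$.
For a weakly increasing finite sequence $\mathbf a$ of integers, $|\mathbf a|$
is the sum of its terms. We put $\hh a=\prod_jh_{c_j}$, where $c_j$ is the
number of terms equal to $j$.

\subsection{Definition of $\chi_M$}
Let $M$ be a module of finite length over a local ring with principal maximal
ideal. Write $\pi_\mu(M)$ for the number of flags of submodules
$M=M_0\supset\dots\supset M_r=0$ in which $M_{i-1}/M_i$ has length $\mu_i$.
Let $\chi_M$ be the series in which $X^\mu$ has coefficient $\pi_\mu(M)$. We
use the same notation for a finite dimensional $k[z]$-module, with length
replaced by dimension over $k$. For $z\in M_m(k)$ we also write $\pi_\mu(z)$
and $\chi_z$. In all cases $\chi_M$ is symmetric, because the Hall algebra is
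commutative \cite[Ch.~II]{Mac}.

For $M=\bigoplus\cO/\epsilon^{\lambda_i}\cO$ we denote $\chi_M$ by
$H_\lambda$. This is the modified Hall--Littlewood function
$\sum_\nu q^{n(\lambda)}K_{\nu\lambda}(q^{-1})s_\nu$. The $H_\lambda$ form a
basis of the symmetric functions over $\mathbb Z[q,q^{-1}]$
\cite[Ch.~III, \S\S3, 6]{Mac}.

\subsection{Two averages}
\begin{lemma}\label{lem.avg}\hfill
\begin{enumerate}
\item For square matrices $z',z''$ over $k$, the average of $\chi_z$ over all
$z=\left(\begin{smallmatrix}z'&\beta\\0&z''\end{smallmatrix}\right)$ is
$\chi_{z'}\chi_{z''}$.
\item The average of $\chi_z$ over $z\in GL_m(k)$ is $h_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix flags stable under $z'$ and $z''$. Let $\fh$ be the space of all
$\beta$, and $\mathfrak q$ the subspace of maps compatible with the two flags.
The flags in the direct sum that induce the given ones are indexed by
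$\theta\in\fh/\mathfrak q$. The flag indexed by $\theta$ is $z$-stable exactly
when $\beta+z'\theta-\theta z''\in\mathfrak q$. This has probability
$|\fh/\mathfrak q|^{-1}$, so on average one such flag is stable.

(2) The group is transitive on flags of each type, so the average number of
fixed flags is $1$.
\end{proof}

\subsection{Definition of $\Phi_{d/e}$}
For integers $n\ge1$ and $\delta\ge0$ put
\[
C_{n,\delta}=\sum_{\mathbf a}q^{|\mathbf a|}\hh a,
\]
the sum being over integer sequences $0=a_0\le a_1\le\dots\le a_{n-1}$ with
$a_i\le\delta i/n$. For coprime positive integers $d,e$ define a linear map
$\Phi^q_{d/e}:\Sym_m\to\Sym_{em}$ by
\begin{equation}\label{eq.Phi}
\Phi^q_{d/e}(h_{m_1}\cdots h_{m_t})
=q^{de\sum_{i<j}m_im_j}\prod_iC_{em_i,dm_i}.
\end{equation}
For example $\Phi^q_{3/2}(h_1)=h_2+qh_1^2$.

\section{Lattices over local rings with two generators}

\subsection{Filtrations of slope $d/e$}\label{sub.filt}
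Let $R$ be a complete noetherian local ring whose maximal ideal $\mathfrak m$
is generated by two elements $x,y$. In discussing $R$ we let $k$ denote its
residue field, assumed finite of cardinality $q$. Let $V\ne0$ be an $R$-module
on which $x$ and $y$ act bijectively. A \emph{lattice} in $V$ is a finitely
generated submodule $L$ with $\bigcup_jx^{-j}L=V$.

Let $d,e$ be coprime positive integers. Choose $i_0,j_0$ with $i_0e+j_0d=1$,
and put
\begin{equation}\label{eq.z}
z=y^ex^{-d},\qquad\varpi=x^{i_0}y^{j_0},\qquad\text{so that}\qquad
x=\varpi^ez^{-j_0},\quad y=\varpi^dz^{i_0}.
\end{equation}
A \emph{filtration of slope $d/e$} is a decreasing family
$(V^j)_{j\in\mathbb Z}$ of lattices such that
\[
xV^j=V^{j+e},\qquad yV^j=V^{j+d}.
\]
Then $zV^j=V^j$, $\varpi V^j=V^{j+1}$ and $\mathfrak mV^j\subset V^{j+1}$.
Hence $M=V^0/V^1$ is a finite dimensional $k[z^{\pm1}]$-module. We call a
lattice $L$ \emph{primitive} if $L\subset V^0$ and the image of $L$ generates
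$M$ over $k[z]$. By Nakayama's lemma this is equivalent to
$R[z,\varpi]L=V^0$.

\begin{theorem}\label{thm.step}
There are finitely many primitive lattices, and
\[
\sum_{L\text{ primitive}}\chi_{L/xL}=\Phi^q_{d/e}(\chi_M).
\]
\end{theorem}
\begin{proof}
See section \ref{sec.proof}. The preparations occupy sections
\ref{sec.graded}--\ref{sec.vol}.
\end{proof}

\subsection{Definition of the type of a planar pair}\label{sub.type}
Let $E$ be a non-archimedean local field with normalized valuation $\val_E$.
A \emph{planar pair} $(R,x)$ consists of an open subring $R\subset\cO_E$ and
an element $x\ne0$, such that the maximal ideal of $R$ is generated by $x$ and
one more element $y$. Put
\[
\mathbf F(R,x)=\sum_L\chi_{L/xL},
\]
where $L$ runs over the $R$-lattices in $E$, taken modulo powers of a
uniformizer of $E$. The sum is finite, since each class has a representative
lying between $\cO_E$ and the conductor of $R$.

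Suppose that $R\ne\cO_E$. Then its maximal ideal is not principal, so
$y\ne0$. Write $\val_E(y)/\val_E(x)=d/e$ in lowest terms, define $z,\varpi$ by
\eqref{eq.z}, and put
\[
R'=R[z,\varpi],\qquad x'=\varpi.
\]
The element $z$ is a unit of $\cO_E$, hence of $R'$, and
$\val_E(\varpi)>0$. By \eqref{eq.z} we have $x,y\in\varpi R'$. So
$R'/\varpi R'$ is a local quotient of $k[z]$, and $(R',x')$ is again a planar
pair. Let $f$ be the degree of the residue field of $R'$ over $k$.

The ring $R'$ is strictly larger than $R$, since otherwise $\varpi$ would
generate the maximal ideal of $R$. Repeating the construction, we therefore
reach a pair $(\cO_E,x_t)$ after some number $t\ge0$ of steps. The resulting
list
\[
(d_1/e_1,f_1),\ \dots,\ (d_t/e_t,f_t),\qquad m=\val_E(x_t)
\]
will be called a \emph{type} of $(R,x)$. It depends on the choices of $y$ made
along the way, and any choices are allowed.

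\begin{theorem}\label{thm.order}
Let $R$ have residue field of cardinality $q$, and put
$q_i=q^{f_1\cdots f_i}$. Then
\[
\mathbf F(R,x)=\Phi^{q}_{d_1/e_1}\psi_{f_1}\,\Phi^{q_1}_{d_2/e_2}\psi_{f_2}
\cdots\Phi^{q_{t-1}}_{d_t/e_t}\psi_{f_t}(h_m).
\]
\end{theorem}
\begin{proof}
If $t=0$ there is one class of lattices, and $\cO_E/x\cO_E$ is uniserial of
length $m$. So $\mathbf F(R,x)=h_m$.

Suppose that $t>0$. An $R'$-lattice $L'$ gives a filtration $V^j=\varpi^jL'$
of slope $d_1/e_1$ on $V=E$. Its primitive lattices are the $R$-lattices $L$
with $R'L=L'$. The $k[z]$-submodules of $M=L'/x'L'$ are its $R'$-submodules,
and their dimensions are $f_1$ times their lengths. Thus $\chi_M$ is
$\psi_{f_1}$ of the corresponding function over $R'$. The map $L\mapsto R'L$
commutes with $E^\times$, so summing Theorem \ref{thm.step} over the classes
of $L'$ gives
\[
\mathbf F(R,x)=\Phi^q_{d_1/e_1}\psi_{f_1}\mathbf F(R',x').
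\]
Now use induction on $t$.
\end{proof}

\section{Formulas for orbital integrals}

\subsection{Definitions of $\mathbf A(\gamma)$ and $\mathbf B(\gamma)$}
Return to $F,\gamma,E,\Lambda$ as in the introduction, and put $K=GL_n(\cO)$.
We define
\[
O_\gamma(\phi)=\int_{E^\times\backslash GL_n(F)}\phi(g^{-1}\gamma g)\,dg,
\]
giving volume $1$ to $K$ and to $\cO_E^\times$. For a composition $\mu$ of
$n$, let $\fp_\mu\subset M_n(\cO)$ consist of the matrices that are block
upper triangular of type $\mu$ modulo $\epsilon$. Let $\phi_\mu$ be
$[K:\fp_\mu^\times]$ times the characteristic function of $\fp_\mu$. Then
$O_\gamma(\phi_\mu)$ is the coefficient of $X^\mu$ in
\[
\mathbf A(\gamma)=\sum_L\chi_{L/\epsilon L}.
\]
Here $L$ runs over the $\gamma$-stable lattices modulo $\Lambda$, and $z$ acts
on $L/\epsilon L$ by $\gamma$. In particular $N(\gamma)$ is the coefficient of
$X_1^n$.

When $\gamma$ is invertible and topologically nilpotent we also put
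\[
\mathbf B(\gamma)=\sum_L\chi_{L/\gamma L}
=\sum_\lambda O_\gamma(1_{K\epsilon^\lambda K})\,H_\lambda,
\]
regarding $L/\gamma L$ as an $\cO$-module. The last sum is over partitions
with at most $n$ parts. Multiplying an invertible $\gamma$ and a double coset
by the same large power of $\epsilon$ does not change the integral. Hence the
functions $\mathbf B$ determine all spherical orbital integrals.

\subsection{The main formula}
There are no stable lattices unless the characteristic polynomial $P$ of
$\gamma$ lies in $\cO[t]$. Assume that it does, and let $P_1,\dots,P_s$ be its
monic irreducible factors. Put
\[
R_i=\cO[t]/(P_i),\qquad \rho=\sum_{i<j}\val\Res(P_i,P_j).
\]
Let $f(R_i)$ be the degree over $k$ of the residue field of $R_i$. The pair
$(R_i,\epsilon)$ is planar, because $R_i/\epsilon R_i$ is a quotient of
$k[t]$. If $\gamma$ is invertible and topologically nilpotent, then $(R_i,t)$
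is planar too, and $f(R_i)=1$.

\begin{theorem}\label{thm.orb}
With no assumption on the characteristic of $F$ or of $k$,
\[
\mathbf A(\gamma)=q^\rho\prod_i\psi_{f(R_i)}\mathbf F(R_i,\epsilon).
\]
If $\gamma$ is invertible and topologically nilpotent, then also
\[
\mathbf B(\gamma)=q^\rho\prod_i\mathbf F(R_i,t).
\]
Each factor $\mathbf F$ is given explicitly by Theorem \ref{thm.order}.
\end{theorem}
\begin{proof}
For $s=1$ this holds by definition. The rest is parabolic descent, which we
check directly. Let $\gamma=\gamma'\oplus\gamma''$ act on $V'\oplus V''$, and
let $\rho'$ be the valuation of the resultant of the two characteristic
polynomials. Let $x$ be $\epsilon$ or $\gamma$. A chain
$L_0\supset\dots\supset L_r=xL_0$ of $\gamma$-stable lattices induces chains
$L'_\bullet$ in $V'$ and $L''_\bullet$ in the quotient $V''$, and the lengths
of the steps add. It suffices to show that each pair
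$(L'_\bullet,L''_\bullet)$ comes from exactly $q^{\rho'}$ chains. Put
$\fh=\Hom_F(V'',V')$ and $\fh_i=\Hom_\cO(L_i'',L'_i)$.

Let $x=\epsilon$, and put $\mathfrak q=\bigcap\fh_i$. The chains in question
are the graphs of those $\theta\in\fh/\mathfrak q$ for which
$\gamma'\theta-\theta\gamma''\in\mathfrak q$. Their number is
$|\det(\ad\gamma;\fh)|^{-1}=q^{\rho'}$.

Let $x=\gamma$, so that stability under $\gamma$ is automatic. A chain is
given by elements $\theta_i\in\fh/\fh_i$ for $0\le i<r$. Putting
$\theta_r=\gamma'\theta_0\gamma''^{-1}$, the conditions are
\[
\theta_i-\theta_{i-1}\in\fh_i^+:=\Hom_\cO(L''_i,L'_{i-1})\qquad(1\le i\le r).
\]
Put $c=\dim V'\cdot\val\det\gamma''$. The endomorphism
$(\theta_i)\mapsto(\theta_i-\theta_{i-1})$ of $\fh^r$ has determinant of
valuation $\rho'-c$, while $\prod_i[\fh_i^+:\fh_{i-1}]=q^c$. So there are
again $q^{\rho'}$ solutions.
\end{proof}

\subsection{Two consequences}
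\begin{corollary}\label{cor.poly}
Each $O_\gamma(\phi_\mu)$ is the value at $q$ of a polynomial with integer
coefficients that depends only on $\mu$, $\rho$, the $f(R_i)$, and types of
the pairs $(R_i,\epsilon)$. Its coefficients are non-negative if all factors
of $E$ are totally ramified over $F$. For invertible topologically nilpotent
$\gamma$, each $O_\gamma(1_{K\epsilon^\lambda K})$ is the value of a Laurent
polynomial depending only on $\lambda$, $\rho$, and types of the pairs
$(R_i,t)$.
\end{corollary}
\begin{proof}
The $\psi_f$ preserve integral symmetric functions. In the basis of products
of $h$'s, the matrix entries of \eqref{eq.Phi} are polynomials in $q$ with
non-negative integer coefficients. In the totally ramified case every $f$
equals $1$.
\end{proof}

For a partition $\lambda$ of $n$ let $\mathfrak n_\lambda$ be the nilradical
of the standard parabolic subalgebra of type $\lambda$, and put
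\[
J_\lambda(\phi)=\int_K\int_{\mathfrak n_\lambda(F)}\phi(gug^{-1})\,du\,dg,
\qquad\vol\mathfrak n_\lambda(\cO)=1.
\]
These are the nilpotent orbital integrals \cite{Ho}. Suppose that $F$ has
characteristic $0$. The Shalika germs $\Gamma_\lambda$ are then characterized
by $O_\gamma(\phi)=\sum\Gamma_\lambda(\gamma)J_\lambda(\phi)$, valid for each
$\phi$ when $\gamma$ is regular semisimple and close enough to $0$
\cite{Sh,Ho}.

\begin{corollary}\label{cor.germ}
For $\gamma$ near $0$, the germs $\Gamma_\lambda(\gamma)$ are the coordinates
of $\mathbf A(\gamma)$ in the basis $\prod_iH_{(1^{\lambda_i})}$ of $\Sym_n$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem.avg}(1), $J_\lambda(\phi_\mu)$ is the coefficient of $X^\mu$
in $\prod_iH_{(1^{\lambda_i})}$. The coefficients of $H_{(1^c)}$ are
$q$-multinomial coefficients. So $H_{(1^c)}$ is a non-zero multiple of the
image of $h_c$ under the automorphism of $\Sym$ that divides the $j$-th power
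sum by $1-q^j$. The products therefore form a basis.
\end{proof}

\subsection{An example}
Let $P=(t^2-\epsilon^3)^2-\epsilon^5t$, and take $x=\epsilon$, $y=\gamma$.
Then $d/e=3/2$, $z=\gamma^2/\epsilon^3$ and $\varpi=\gamma/\epsilon$. We have
$(z-1)^2=\varpi$, so $R'=\cO_E$, $f=1$ and $m=2$. Therefore
$\mathbf A(\gamma)=C_{4,6}$, and
\[
N(\gamma)=1+q+2q^2+3q^3+4q^4+4q^5+4q^6+3q^7+q^8.
\]
The coefficients are the Betti numbers found in \cite{Pi} for the complex
branch with semigroup $\langle4,6,13\rangle$. For $F=\mathbb Q_2$ the
extension $E/F$ is totally wildly ramified, and $N(\gamma)=1123$.

\section{Graded chains}\label{sec.graded}

\subsection{Set-up for this section}
Fix $k$, $d$, $e$ and an integer $r\ge1$. Grade $k[x^{\pm1},y^{\pm1}]$ by
$\deg x=e$, $\deg y=d$. Its degree $0$ part is $k[z^{\pm1}]$. For a
$k[z^{\pm1}]$-module $M$ of dimension $m$ put
\[
\tilde M=M\otimes_{k[z^{\pm1}]}k[x^{\pm1},y^{\pm1}].
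\]
Each graded piece $\tilde M_j$ has dimension $m$, and $\tilde M$ is free of
rank $em$ over $k[x^{\pm1}]$.

A \emph{graded chain} in $\tilde M$ is a family $(N_i)_{i\in\mathbb Z}$ of
finitely generated graded $k[x]$-submodules, each spanning $\tilde M$ over
$k[x^{\pm1}]$, with $N_{i+1}\subset N_i$ and $N_{i+r}=xN_i$. Write $N_{i,j}$
for the part of $N_i$ of degree $j$. The \emph{shape} of the chain is the
function $(i,j)\mapsto\dim N_{i,j}$. We say that the chain is
\begin{itemize}
\item \emph{stable} if $yN_i\subset N_i$ for all $i$,
\item \emph{positive} if $N_{0,j}=0$ for $j<0$,
\item \emph{primitive} if it is positive and $N_{0,0}$ generates $M$ over
$k[z]$.
\end{itemize}

A stable primitive chain satisfies
\begin{equation}\label{eq.bound}
N_{0,j}=\tilde M_j\qquad(j\ge dem).
\end{equation}
Indeed $M=\sum_{c<m}z^cN_{0,0}$, and in each such degree $j$ there is a
monomial $u$ with $uz^c\in k[x,y]$ for $0\le c<m$. So for given $m$ only
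finitely many shapes of stable primitive chains occur.

Choose a homogeneous basis of $N_0/xN_0$ compatible with the images of the
$N_i$, and lift it. We get a homogeneous $k[x]$-basis $(\bar w_a)$ of $N_0$
and levels $0\le\ell(a)<r$ with the following property. For $0\le i\le r$, a
basis of $N_i$ is formed by the $\bar w_a$ with $\ell(a)\ge i$ and the
$x\bar w_a$ with $\ell(a)<i$. We call such a basis \emph{adapted}. Its levels
and degrees are determined by the shape.

\subsection{Surjectivity of $\ad y$}\label{sub.surj}
Let $N'$, $N''$ be stable graded chains in $\tilde M'$, $\tilde M''$. Put
\[
\fg=\Hom_{k[x^{\pm1}]}(\tilde M'',\tilde M'),\qquad
\fp=\{\theta\in\fg:\theta N''_i\subset N'_i\text{ for all }i\}.
\]
In an adapted basis of $N''$, the condition defining $\fp$ says that
$\theta\bar w_a\in N'_{\ell(a)}$ for all $a$. Hence the dimension of each
graded piece $(\fg/\fp)_s$ depends only on the two shapes, and is $0$ for
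large $s$. The map $\ad y:\theta\mapsto y\theta-\theta y$ has degree $d$ and
preserves $\fp$.

\begin{lemma}\label{lem.surj}
If $N'$ is primitive and $N''$ is positive, then
\[
\ad y:(\fg/\fp)_s\to(\fg/\fp)_{s+d}
\]
is surjective for every $s\ge0$.
\end{lemma}
\begin{proof}
The trace over $k[x^{\pm1}]$ identifies the dual of $\fg_{s+d}$ with the space
of $k[x^{\pm1}]$-linear maps $\eta:\tilde M'\to\tilde M''$ of degree $-s-d$.
Suppose that $\eta$ annihilates $\fp_{s+d}$ and $\ad y(\fg_s)$. The second
condition says that $\eta$ commutes with $y$. Since $\fp$ contains
$x\Hom_{k[x]}(N''_0,N'_0)$, the first implies that $\eta N'_0\subset N''_0$.
Then $\eta N'_{0,0}\subset N''_{0,-s-d}=0$. But $N'_{0,0}$ generates
$\tilde M'$ over $k[x^{\pm1},y^{\pm1}]$, so $\eta=0$.
\end{proof}

\subsection{Dependence of the number of chains on $z$}
Call a function on $GL_m(k)$ \emph{unipotent} if it is a linear combination of
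the permutation characters $\pi_\nu$. The irreducible constituents of the
$\pi_\nu$ are unipotent in this sense \cite{St}.

Let $M=k^m$, with $z$ acting by an element of $GL_m(k)$. For a shape $\sigma$
let $b_\sigma(z)$ be the number of stable chains of shape $\sigma$ in
$\tilde M$, and let $c_\sigma(z)$ be the number of these that are primitive.

\begin{proposition}\label{prop.unip}
The functions $b_\sigma$ and $c_\sigma$ are unipotent.
\end{proposition}
\begin{proof}
Given a graded chain, define decreasing filtrations $\mathcal F^c$ of $M$ by
$\mathcal F^c_i=y^{-c}N_{i,cd}$. The numbers $cd$ with $0\le c<e$ represent
all classes modulo $e$, and $N_{i+r,j+e}=xN_{i,j}$. So graded chains
correspond bijectively to $e$-tuples $(\mathcal F^0,\dots,\mathcal F^{e-1})$
of finite filtrations. The shape prescribes the dimensions of their terms.
Stability means that
\[
\mathcal F^0_i\subset\mathcal F^1_i\subset\dots\subset\mathcal F^{e-1}_i
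\subset z^{-1}\mathcal F^0_{i-rd}\qquad\text{for all }i.
\]
Let $\mathcal B$ be the partial flag variety over $k$ in which $\mathcal F^0$
lies. Summing over $\mathcal F^1,\dots,\mathcal F^{e-1}$ first, we find that
\[
b_\sigma(z)=\sum_{\mathcal F\in\mathcal B(k)}T(\mathcal F,z^{-1}\mathcal F)
\]
for a $GL_m(k)$-invariant kernel $T$. This is the trace on
$\mathbb C[\mathcal B(k)]$ of the action of $z$ composed with an intertwining
operator. So $b_\sigma$ is a linear combination of irreducible characters
occurring in $\mathbb C[\mathcal B(k)]$, and is unipotent.

For $c_\sigma$ we use induction on $m$, and we may assume that $\sigma$ is the
shape of a positive chain. Given a stable chain $N$ of shape $\sigma$, put
$M'=k[z]N_{0,0}$ and $M''=M/M'$. The induced chain $N'$ in $\tilde M'$ is
primitive, and the induced chain $N''$ in $\tilde M''$ has $N''_{0,j}=0$ for
$j\le0$. Conversely, take a submodule $M'$ and stable chains $N',N''$ with
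these properties. Any chain $N$ inducing them is positive and has
$k[z]N_{0,0}=M'$.

To count these $N$, choose a graded $k[x^{\pm1}]$-linear splitting
$\tilde M=\tilde M'\oplus\tilde M''$, and let $\beta\in\fg_d$ be the
off-diagonal block of $y$. Lifting an adapted basis of $N''$ shows that
$N=(1+\theta)(N'\oplus N'')$ for a unique $\theta\in(\fg/\fp)_0$. This chain
is stable exactly when $\beta+\ad y(\theta)\in\fp$. By Lemma \ref{lem.surj}
the number of solutions is $q^{u(\sigma',\sigma'')}$, where
\[
u(\sigma',\sigma'')=\dim(\fg/\fp)_0-\dim(\fg/\fp)_d
\]
depends only on the shapes $\sigma',\sigma''$ of $N',N''$. Therefore
\[
b_\sigma(z)=\sum_{\sigma'+\sigma''=\sigma}q^{u(\sigma',\sigma'')}
\sum_{M'}c_{\sigma'}(M')\,b_{\sigma''}(M/M').
\]
The outer sum is finite, and is restricted to $\sigma''$ with
$\sigma''(0,j)=0$ for $j\le0$. The inner sum is over submodules of the
dimension determined by $\sigma'$.

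The term with $M'=M$ is $c_\sigma(z)$. In every other term $c_{\sigma'}$ is
unipotent by induction. Those terms are therefore unipotent, because
$\sum_{M'}\pi_{\nu'}(M')\pi_{\nu''}(M/M')=\pi_{(\nu'',\nu')}(M)$.
\end{proof}

\section{Lifting graded chains by successive approximations}

\subsection{Set-up for this section}
Let $R$, $V$, $V^j$, $M$ be as in \ref{sub.filt}. Then
$\gr V=\bigoplus V^j/V^{j+1}$ is $\tilde M$. A \emph{chain} in $V$ is a
decreasing family $(L_i)_{i\in\mathbb Z}$ of lattices with $L_{i+r}=xL_i$. The
modules $N_i=\gr L_i$ form a stable graded chain, which is primitive exactly
when $L_0$ is. The length of $L_{i-1}/L_i$ is $\dim N_{i-1}/N_i$.

Now fix a stable primitive graded chain $N$, with adapted basis $(\bar w_a)$
of degrees $\deg a$. Define $\fg$ and $\fp$ as in \ref{sub.surj}, taking
$N'=N''=N$.

\begin{proposition}\label{prop.lift}
The number of chains in $V$ with associated graded chain $N$ is $q^\kappa$,
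where $\kappa=\sum_{s=1}^d\dim(\fg/\fp)_s$. In particular it depends only on
$q$, $d$, $e$ and the shape of $N$.
\end{proposition}
\begin{proof}
We first introduce coordinates. Choose set-theoretic sections, all written
$u\mapsto[u]$ and sending $0$ to $0$, of $R\to k$ and of each
$V^j\to\tilde M_j$. Choose graded complements $C_a$ to $N_{\ell(a)}$ in
$\tilde M$, and put
$\mathfrak c=\{\theta\in\fg:\theta\bar w_a\in C_a\text{ for all }a\}$. Thus
$\fg=\mathfrak c\oplus\fp$.

The matrix entries of a homogeneous $\tau\in\fp$ are monomials, say
$\tau\bar w_a=\sum_bu_{ab}x^{c_{ab}}\bar w_b$ with $u_{ab}\in k$ and
$c_{ab}\ge0$. Put $[\tau]_{ab}=[u_{ab}]x^{c_{ab}}\in R$. Let $\tau_0\in\fp_d$
be multiplication by $y$. Given $\theta_s\in\mathfrak c_s$ and
$\tau_s\in\fp_{s+d}$ for all $s\ge1$, define
\begin{equation}\label{eq.w}
w_a=[\bar w_a]+\sum_{s\ge1}[\theta_s\bar w_a],\qquad
Y_{ab}=\sum_{s\ge0}[\tau_s]_{ab}.
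\end{equation}
We claim that the chains to be counted correspond bijectively to the sequences
$(\theta_s,\tau_s)_{s\ge1}$ for which
\begin{equation}\label{eq.rel}
yw_a=\sum_bY_{ab}w_b\qquad\text{for all }a.
\end{equation}

Start with a chain $L_\bullet$ such that $\gr L_\bullet=N$. Take a lift of
$\bar w_a$ to $L_{\ell(a)}$, and correct it degree by degree using elements of
$L_{\ell(a)}$. This produces an element $w_a\in L_{\ell(a)}$ of the form
\eqref{eq.w}. It is unique, since the leading term of the difference of two
such elements would lie in $C_a\cap N_{\ell(a)}=0$. The monomials
$x^c\bar w_b$ lying in $N_i$ form a $k$-basis of $N_i$. So every element of
$L_i$ has a unique convergent expansion $\sum[u_{b,c}]x^cw_b$ over these
monomials. In particular the $w_a$ determine the chain. Expanding
$yw_a\in L_{\ell(a)}$ gives the unique $\tau_s$ satisfying \eqref{eq.rel}.

Conversely, start with a solution of \eqref{eq.rel}, and fix $i$. Let
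$L^{(j)}$ be the $R$-span of the elements $x^cw_b$ for which $x^c\bar w_b$
lies in $N_i$ and has degree at least $j$. Let $L_i$ be the common value of
$L^{(j)}$ for very negative $j$. Clearly $xL^{(j)}\subset L^{(j+e)}$. Since
each $\tau_s$ preserves $N_i$, equation \eqref{eq.rel} gives
$yL^{(j)}\subset L^{(j+d)}$. Hence $\mathfrak mL^{(j)}\subset L^{(j+1)}$, and
$L^{(j)}/L^{(j+1)}$ is spanned over $k$ by the generators of degree $j$. Their
images in $\tilde M_j$ are linearly independent, so
$L^{(j)}\cap V^{j+1}=L^{(j+1)}$. By induction $L_i\cap V^j=L^{(j)}$ for all
$j$, and therefore $\gr L_i=N_i$. By Nakayama's lemma $L_i$ contains $V^j$ for
large $j$, so it is a lattice. The $L_i$ form a chain, and the two
constructions are inverse to each other. This proves the claim.

It remains to solve \eqref{eq.rel}. By the choice of $\tau_0$ it always holds
modulo $V^{\deg a+d+1}$. Suppose that the terms of index less than $s$ have
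been chosen so that it holds modulo $V^{\deg a+d+s}$. Modulo the next step of
the filtration it reads
\[
y\theta_s-\theta_sy-\tau_s=\varepsilon_s,
\]
where $\varepsilon_s\in\fg_{s+d}$ depends only on the earlier terms. The left
side is a linear map $\mathfrak c_s\oplus\fp_{s+d}\to\fg_{s+d}$, and it is
surjective by Lemma \ref{lem.surj}. So the number of choices for
$(\theta_s,\tau_s)$ is $q$ to the power
$\dim(\fg/\fp)_s-\dim(\fg/\fp)_{s+d}$. The sum of these exponents over
$s\ge1$ is $\kappa$.
\end{proof}

\subsection{Existence of a universal operator}
\begin{corollary}\label{cor.exist}
There is a linear map $\Psi:\Sym_m\to\Sym_{em}$, depending only on $k,d,e,m$,
with the following property. For all $R$, $V$, $V^j$ as in \ref{sub.filt} with
residue field $k$ and $\dim M=m$, there are finitely many primitive lattices,
and
\[
\sum_{L\text{ primitive}}\chi_{L/xL}=\Psi(\chi_M).
\]
\end{corollary}
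\begin{proof}
By \eqref{eq.bound} a primitive lattice lies between $V^0$ and $V^{dem}$. The
coefficient of $X^\mu$ on the left counts chains with $L_0$ primitive and with
steps of lengths $\mu_1,\dots,\mu_r$. By Proposition \ref{prop.lift} it equals
a finite sum $\sum_\sigma q^{\kappa(\sigma)}c_\sigma(z)$. By Proposition
\ref{prop.unip} this is a fixed linear combination of the coefficients
$\pi_\nu(z)$ of $\chi_M$.
\end{proof}

\section{Volumes of Newton strata}\label{sec.vol}

\subsection{Definition of $\mathbf V(\nu)$}
Let $F$ be any local field with residue field $k$, for instance
$k((\epsilon))$. Normalize additive Haar measure by $\vol M_n(\cO)=1$, and
write $\bar\gamma$ for the reduction of $\gamma$ modulo $\epsilon$.

A \emph{polygon} $\nu$ is a list of \emph{sides}
$(n_1,\delta_1),\dots,(n_t,\delta_t)$ of integers, with $n_i\ge1$ and
$0\le\delta_1/n_1<\dots<\delta_t/n_t$. Put $n=\sum n_i$. Let
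$S_\nu\subset M_n(\cO)$ consist of the matrices having $n_i$ eigenvalues of
valuation $\delta_i/n_i$ for each $i$. Put
\[
\mathbf V(\nu)=\frac1{\vol GL_n(\cO)}\int_{S_\nu}\chi_{\bar\gamma}\,d\gamma.
\]
The coefficient of $X^\mu$ in $\mathbf V(\nu)$ is
$\vol(S_\nu\cap\fp_\mu)/\vol\fp_\mu^\times$. For a polygon with one side we
write $\mathbf V(n,\delta)$.

\subsection{Valuation of the Jacobian}
Let $(n_i,\delta_i)$ be any list of sides, with slopes not necessarily
distinct. Let $\fb$ be the algebra of block upper triangular matrices with
blocks of sizes $n_i$, and give $\fb(\cO)$ volume $1$. Let
$\fb^*\subset\fb(F)$ be the open set where the $i$-th diagonal block has all
eigenvalues of valuation $\delta_i/n_i$. Averaging over the off-diagonal
blocks by Lemma \ref{lem.avg}(1), we get
\begin{equation}\label{eq.block}
\frac1{\vol\fb(\cO)^\times}\int_{\fb^*\cap\fb(\cO)}\chi_{\bar\gamma}\,d\gamma
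=\prod_i\mathbf V(n_i,\delta_i).
\end{equation}

\begin{lemma}\label{lem.jac}
For every polygon $\nu$,
\[
\mathbf V(\nu)=q^{-\sum_{i<j}\delta_in_j}\prod_i\mathbf V(n_i,\delta_i).
\]
\end{lemma}
\begin{proof}
An element of $S_\nu$ preserves a unique flag on whose $i$-th quotient its
eigenvalues have valuation $\delta_i/n_i$. The group $K=GL_n(\cO)$ is
transitive on flags of this type. So conjugation is a bijection
\[
K\times_{\fb(\cO)^\times}\bigl(\fb^*\cap\fb(\cO)\bigr)\to S_\nu.
\]
Up to a unit, its Jacobian at $(g,\gamma)$ is $\det(\ad\gamma;M_n/\fb)$. This
is the product of the differences of eigenvalues from distinct blocks, so its
valuation is $\sum_{i<j}n_in_j(\delta_i/n_i)$. The compact manifold
$K/\fb(\cO)^\times$ has volume $\vol K/\vol\fb(\cO)^\times$. Now apply
\eqref{eq.block} and the change of variables formula, which holds in all
characteristics \cite[\S7.4]{Ig}.
\end{proof}

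\subsection{Strata with one slope}
\begin{proposition}\label{prop.vol}
We have $\mathbf V(n,\delta)=q^{-n\delta}C_{n,\delta}$.
\end{proposition}
\begin{proof}
Let $\mathcal P(n,\delta)$ be the set of integer sequences
$0\le b_1\le\dots\le b_n=\delta$. Let $\mathbf W(n,\delta)$ be the sum of
$q^{-|\mathbf b|}\hh b$ over those $\mathbf b\in\mathcal P(n,\delta)$ with
$b_i\ge\delta i/n$ for all $i$. The substitution $a_i=\delta-b_{n-i}$ shows
that $\mathbf W(n,\delta)=q^{-n\delta}C_{n,\delta}$. We prove that
$\mathbf V(n,\delta)=\mathbf W(n,\delta)$ by induction on $n$.

By Lemma \ref{lem.det} of the appendix, the sum of $\mathbf V(\nu)$ over all
polygons with $\sum n_i=n$ and $\sum\delta_i\le\delta$ has coefficient of
$X^\mu$ equal to
\[
\prod_i\prod_{j=1}^{\mu_i}\frac{1-q^{-\delta-j}}{1-q^{-j}}
=\prod_ih_{\mu_i}(1,q^{-1},\dots,q^{-\delta}).
\]
So that sum is the degree $n$ part of
$\prod_i\prod_{j=0}^\delta(1-q^{-j}X_i)^{-1}$. This is also the sum of
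$q^{-|\mathbf b|}\hh b$ over $0\le b_1\le\dots\le b_n\le\delta$. Subtracting
the same identity for $\delta-1$ (when $\delta>0$), we get
\begin{equation}\label{eq.total}
\sum_\nu\mathbf V(\nu)=\sum_{\mathbf b\in\mathcal P(n,\delta)}
q^{-|\mathbf b|}\hh b,
\end{equation}
where now $\sum n_i=n$ and $\sum\delta_i=\delta$.

Group the terms on the right according to the lower convex hull $\nu$ of the
points $(0,0)$ and $(i,b_i)$. Cut $\mathbf b$ at the vertices of $\nu$, and
translate each piece to the origin. The $j$-th piece $\mathbf b^{(j)}$ is then
an arbitrary sequence of the kind occurring in $\mathbf W(n_j,\delta_j)$, and
\[
|\mathbf b|=\sum_j|\mathbf b^{(j)}|+\sum_{i<j}\delta_in_j.
\]
Every side after the first has positive slope, so different pieces of
$\mathbf b$ have no value in common. Hence
$\hh b=\prod_jh\langle\mathbf b^{(j)}\rangle$, and the terms belonging to
$\nu$ add up to
\[
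q^{-\sum_{i<j}\delta_in_j}\prod_i\mathbf W(n_i,\delta_i).
\]
If $\nu$ has at least two sides, this equals $\mathbf V(\nu)$ by Lemma
\ref{lem.jac} and induction. Cancelling these terms from \eqref{eq.total}
leaves $\mathbf V(n,\delta)=\mathbf W(n,\delta)$.
\end{proof}

\section{Proof of Theorem \ref{thm.step}}\label{sec.proof}

We must show that the map $\Psi$ of Corollary \ref{cor.exist} is
$\Phi^q_{d/e}$. Since $\Psi$ does not depend on $R$, we may compute it with
$R=\cO[[y]]$ and $x=\epsilon$, where $F$ is as in section \ref{sec.vol}. We do
so by evaluating \eqref{eq.block} in a second way.

\subsection{Filtrations attached to elements of $\fb^*$}
Fix positive integers $m_1,\dots,m_t$ with sum $m$, and put $n_i=em_i$,
$\delta_i=dm_i$, $n=em$. Form $\fb$ and $\fb^*$ for these sides, and put
$B=\fb(F)^\times$. The set $\fb^*$ consists of the elements of $\fb(F)$ all of
whose eigenvalues have valuation $d/e$. Each $\gamma\in\fb^*$ makes $V=F^n$ an
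$R$-module, with $y$ acting by $\gamma$.

The operators $z^{\pm1}$ and $\varpi$ of \eqref{eq.z} are integral over $\cO$.
So every $\gamma$-stable lattice $L$ is primitive for exactly one filtration
of slope $d/e$, namely $V^j=\varpi^j\cO[z,\varpi]L$.

Let $\mathcal Y$ be the set of decreasing families $V^\bullet$ of
$\cO$-lattices with $\epsilon V^j=V^{j+e}$, for which the set
\[
S(V^\bullet)=\{\gamma\in\fb(F):\gamma V^j=V^{j+d}\text{ for all }j\}
\]
is non-empty. Note that $S(V^\bullet)\subset\fb^*$. Take
$V^\bullet\in\mathcal Y$, and consider the filtration it induces on the $i$-th
quotient of the flag defining $\fb$. The dimensions of its steps are periodic
modulo both $e$ and $d$, so they all equal $m_i$.

For $0\le j<e$ choose a basis of $V^j/V^{j+1}$ compatible with the induced
flag, and lift it compatibly with the flag in $V$. Together these give a basis
of $V$ that splits both the flag and the filtration. Two facts follow. The
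group $B$ is transitive on $\mathcal Y$. And the stabilizer $U\subset B$ of
$V^\bullet$ maps onto the product, over $0\le j<e$, of the parabolic subgroups
of $GL(V^j/V^{j+1})$ preserving the induced flags.

The set $S(V^\bullet)$ is a coset $\gamma_0U$. The action of $z$ on
$M=V^0/V^1$ is the composite of the $e$ maps $\gr_{cd}V\to\gr_{(c+1)d}V$
induced by $\gamma$, followed by $\epsilon^{-d}$. As $\gamma$ ranges over the
coset, these $e$ maps are independent and uniformly distributed among
flag-preserving isomorphisms. So $z$ is uniformly distributed in a parabolic
subgroup of $GL_m(k)$ with blocks $m_1,\dots,m_t$. By Lemma \ref{lem.avg},
\begin{equation}\label{eq.mean}
\text{the average of $\chi_M$ over $S(V^\bullet)$ is }h_{m_1}\cdots h_{m_t}.
\end{equation}

\subsection{Counting pairs in two ways}
Consider pairs $(L,V^\bullet)$, with $L$ an $\cO$-lattice and
$V^\bullet\in\mathcal Y$. Let $S(L,V^\bullet)$ be the set of
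$\gamma\in S(V^\bullet)$ for which $L$ is stable and primitive. Let
$U(L,V^\bullet)$ be the stabilizer of the pair in $B$, a compact open subset
of $\fb(F)$. Put
\[
I(L,V^\bullet)=\frac1{\vol U(L,V^\bullet)}
\int_{S(L,V^\bullet)}\chi_{L/\epsilon L}\,d\gamma,
\]
using the additive measure on $\fb(F)$ in both places. Conjugation by an
element of $B$ multiplies numerator and denominator by the same factor. So
$I(L,V^\bullet)$ depends only on the $B$-orbit of the pair. Let $I$ be the sum
over all orbits. By \eqref{eq.bound} only finitely many of them contribute.

A compact subgroup of $B$ preserves the additive measure, under both
translation and conjugation. In particular the index of one compact open
subgroup in another is the ratio of their volumes.

The group $B$ is transitive on lattices, so we may compute $I$ by fixing
$L=\cO^n$ and summing over $V^\bullet$. The sets $S(\cO^n,V^\bullet)$
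partition $\fb^*\cap\fb(\cO)$. Thus $I$ is the left side of \eqref{eq.block},
and Proposition \ref{prop.vol} gives
\[
I=\prod_iq^{-n_i\delta_i}C_{n_i,\delta_i}.
\]

We may instead fix $V^\bullet$ and sum over $L$. Corollary \ref{cor.exist} and
\eqref{eq.mean} then give
\[
I=\frac1{\vol U}\int_{\gamma_0U}\Psi(\chi_M)\,d\gamma
=\frac{\vol(\gamma_0U)}{\vol U}\,\Psi(h_{m_1}\cdots h_{m_t}).
\]
Left multiplication by $\gamma_0$ on $\fb(F)$ has determinant of valuation
$\sum_{i\le j}\delta_in_j$. Comparing the two expressions for $I$, we find
that
\[
\Psi(h_{m_1}\cdots h_{m_t})=q^{\sum_{i<j}\delta_in_j}\prod_iC_{n_i,\delta_i}.
\]
Since $\delta_in_j=de\,m_im_j$, the right side is \eqref{eq.Phi}. The products
$h_{m_1}\cdots h_{m_t}$ span $\Sym_m$, so $\Psi=\Phi^q_{d/e}$. This proves
Theorem \ref{thm.step}, and with it Theorems \ref{thm.order} and
\ref{thm.orb}. \qed

\section{Appendix. The valuation of a determinant}

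\subsection{Determinants in a parahoric subalgebra}
The last step in the following proof is the row-by-row count familiar from
$q$-rook theory \cite{Ha}.

\begin{lemma}\label{lem.det}
Let $\delta\ge0$. The proportion of $\gamma\in\fp_\mu$ with
$\val\det\gamma\le\delta$ is
\[
\prod_i\prod_{j=1}^{\mu_i}(1-q^{-\delta-j}).
\]
\end{lemma}
\begin{proof}
First take $\fp_\mu=M_c(\cO)$. By Hermite normal form, $\cO^c$ has
$h_s(1,q,\dots,q^{c-1})$ sublattices of colength $s$. So the matrices with
$\val\det=s$ have volume $\vol GL_c(\cO)\cdot h_s(q^{-1},\dots,q^{-c})$.
Summing over $s\le\delta$ gives
\[
\vol GL_c(\cO)\cdot h_\delta(1,q^{-1},\dots,q^{-c})
=\prod_{j=1}^c(1-q^{-\delta-j}).
\]
The product on the right is also correct for $-c\le\delta<0$, where it
vanishes.

In general, fix the reduction $\bar\gamma$, and let $c$ be its corank. The
lift $\gamma$ is uniformly distributed in a coset of $\epsilon M_n(\cO)$.
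Taking a Schur complement, we see that $\val\det\gamma$ is distributed as
$c+\val\det\gamma_1$, with $\gamma_1$ uniform in $M_c(\cO)$. The conditional
probability that $\val\det\gamma\le\delta$ is therefore
\[
\prod_{j=1}^c(1-q^{c-\delta-j}).
\]
This is the probability that a uniform $c\times\delta$ matrix over $k$ has
rank $c$. Equivalently, it is the probability that $(\bar\gamma\mid Z)$ has
rank $n$, where $Z$ is a uniform $n\times\delta$ matrix over $k$.

Now let $\bar\gamma$ vary as well, and choose the rows of $(\bar\gamma\mid Z)$
from the bottom up. A row in the $i$-th block is uniform in a space of
dimension $\delta+\mu_i+\dots+\mu_r$, and this space contains all the rows
below it. So, given that the lower rows are independent, the $\mu_i$ rows of
this block keep them independent with probability
$\prod_{j=1}^{\mu_i}(1-q^{-\delta-j})$.
\end{proof}

\end{document}
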